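\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{inner}{Theorem}
\newenvironment{lettered}[1]{\renewcommand\theinner{#1}\inner}{\endinner}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\rd}{\mathrm d}
\newcommand{\dA}{\,\mathrm dA}
\newcommand{\mc}{m_{\rm conc}}
\newcommand{\mreg}{\mu_{\rm reg}}
\newcommand{\cM}{\mathcal M}
\newcommand{\Haus}{\mathcal H^1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Critical points of high-frequency eigenfunctions via compensated compactness, and application to chaotic surfaces}
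\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Yau asked how the number of critical points of a Laplace eigenfunction grows with its frequency $\lambda$. Xie, Yau, and Zhang recently proved the lower bound $c\lambda$ on every closed surface other than certain symmetric tori. This order is attained on the round sphere and the square torus.

We prove that it is never attained when the geodesic flow is Anosov, and in particular never in negative curvature. On such a surface, the number of critical points in any nonempty open set, divided by $\lambda$, tends to infinity along every sequence of eigenfunctions. For ergodic surfaces and billiards the same holds along a subsequence of density one.

Both results follow from a local theorem valid on every smooth surface: if solutions of the Helmholtz equation have $O(\lambda)$ critical points, then their semiclassical measure is the sum of a part carried by a locally finite union of geodesics and a part that has a density on the surface and only one line of propagation at almost every point.
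\end{abstract}

\section{Introduction}

\subsection{Context: Yau's problem and the results of \cite{GY} and \cite{XYZ}}

Let $(M,g)$ be a smooth Riemannian surface and let $u$ be a real solution of
\begin{equation}\label{eq:Helm}
\Delta u+\lambda^2u=0 .
\end{equation}
For $U\subset M$, let $N(u;U)\in\{0,1,\dots,\infty\}$ be the number of points of $U$ at which $\nabla u=0$. Yau \cite[Problem 76]{Yau} asked how this number grows with $\lambda$ when $M$ is closed.

The answer depends on the metric. Jakobson and Nadirashvili \cite{JN} found a torus on which $N(u;M)$ stays bounded along a sequence of eigenfunctions, while Buhovsky, Logunov, and Sodin \cite{BLS} found one on which infinitely many eigenfunctions have infinitely many isolated critical points. Gu and Yau \cite{GY} proved that $N(u;M)\to\infty$ on every closed connected orientable surface other than a torus with a Killing field. Xie, Yau, and Zhang \cite[Theorem 1.1]{XYZ} then proved that
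\begin{equation}\label{eq:XYZ}
N(u;M)\geq c\lambda
\end{equation}
on every closed connected surface other than a nonflat torus with infinite isometry group.

The examples in \cite{XYZ} showing that \eqref{eq:XYZ} is sharp all have integrable geodesic flow. For chaotic flows, Berry's random-wave model \cite{Berry} predicts order $\lambda^2$ critical points in each open set. To our knowledge, however, \eqref{eq:XYZ} is the best bound available for a general negatively curved surface. This leaves three questions open.
\begin{itemize}
\item[(Q1)] Can the order in \eqref{eq:XYZ} be attained on a negatively curved surface?
\item[(Q2)] On such a surface, does every open set contain many critical points?
\item[(Q3)] On a general surface, what do eigenfunctions with $O(\lambda)$ critical points look like?
\end{itemize}

\subsection{Informal statement of the main results}

Theorem \ref{thm:B} answers (Q1) in the negative and (Q2) in the affirmative. Theorem \ref{thm:C} is its analogue for ergodic surfaces and billiards. Both follow from an answer to (Q3) in terms of semiclassical measures, which is stated precisely in \S\ref{sec:statement}.

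\begin{lettered}{A$'$}[Informal statement of the general result]
If a sequence of solutions of \eqref{eq:Helm} has $O(\lambda)$ critical points, then in the limit its mass splits into
\begin{itemize}
\item[(i)] a part concentrated on geodesics of locally finite total length, and
\item[(ii)] a part that has a density on the surface and, at almost every point, travels along a single line.
\end{itemize}
\end{lettered}

\subsection{The main result applied to Anosov surfaces}

\subsubsection{Background definitions}

We identify vectors and covectors using $g$, and write $\pi:SM\to M$ for the unit tangent bundle and $\rd A$ for the area measure.

\begin{definition}[Semiclassical measure]
Let $u_j$ solve \eqref{eq:Helm} with $\lambda=\lambda_j\to\infty$, and be bounded in $L^2_{\rm loc}(M)$. The sequence has semiclassical measure $\mu$, a nonnegative Radon measure on $SM$, if
\[
\big\langle \operatorname{Op}_{1/\lambda_j}(a)u_j,u_j\big\rangle\to\int_{SM}a\,\rd\mu\quad\text{for all }a\in C_c^\infty(T^*M).
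\]
\end{definition}

An \emph{Anosov surface} is a closed connected Riemannian surface whose geodesic flow is Anosov. Every closed connected surface of negative curvature is Anosov.

\begin{theorem}[Full support {\cite[Theorem 3]{DJN}}]\label{thm:DJN}
On an Anosov surface, every semiclassical measure of $L^2$-normalised eigenfunctions has support equal to $SM$.
\end{theorem}

\subsubsection{Theorem \ref{thm:A} applied to Anosov surfaces}

\begin{lettered}{B}[Superlinear growth for all eigenfunctions]\label{thm:B}
Let $M$ be an Anosov surface and let $U\subset M$ be open and nonempty. For every $L>0$ there exists $\lambda_0$ such that every real eigenfunction $u$ of frequency $\lambda\geq\lambda_0$ satisfies
\[
N(u;U)\geq L\lambda .
\]
\end{lettered}

\begin{remark}[The significance of Theorem \ref{thm:B}]
Theorem \ref{thm:B} improves \eqref{eq:XYZ} both in the order of growth and by being local. It needs no arithmetic structure, symmetry, or genericity of the metric, and it has no exceptional eigenfunctions. The proof is by compactness and gives no rate at which $N(u;U)/\lambda$ diverges. In particular, we do not prove the predicted order $\lambda^2$.
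\end{remark}

\subsection{The main result applied to ergodic surfaces and billiards}

\begin{lettered}{C}[Superlinear growth for almost all eigenfunctions]\label{thm:C}
Let $M$ be either a closed surface with ergodic geodesic flow, or a bounded planar domain with piecewise smooth boundary and ergodic billiard flow. Let $(u_j)$ be a real orthonormal basis of eigenfunctions, ordered by frequency, with Dirichlet conditions in the second case. Then there is a subsequence of density one along which
\[
N(u_j;U)/\lambda_j\to\infty\quad\text{for every nonempty open }U\subset M .
\]
\end{lettered}

Theorem \ref{thm:C} applies, for example, to the Bunimovich stadium.

\subsection{Informal discussion of the ideas behind Theorem \ref{thm:A}}

\paragraph{How the results of \cite{GY,XYZ} were obtained.}
Put $e=u^2+\lambda^{-2}|\nabla u|^2$ and $n=\nabla u/|\nabla u|$. For a single standing plane wave, both $e$ and the line $\R n$ are constant. Gu and Yau used an index formula on the closed surface to bound a weighted integral of $|\nabla e|^2$ by $N(u;M)$. Xie, Yau, and Zhang derived approximate conservation laws for $e$ and $n$, with errors of size $N(u;M)/\lambda$. If $N(u;M)=o(\lambda)$, the errors vanish in the limit, and the limit is holomorphic. We use the identities from these papers, which we recall with proofs in \S\ref{sec:identities}, as well as a smoothing argument from \cite{XYZ}.

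\paragraph{What changes when there are order $\lambda$ critical points.}
The errors now survive in the limit as measures. Moreover, $u$ can put all its mass on a set of vanishing area, where convergence in measure gives no information. The proof of Theorem \ref{thm:A} has four parts.

First, we localise the index formula. Cutting it off produces a term that is singular at the critical points, and we control this term using Bochner's formula.

Second, we show that the field $y=n/e$ satisfies one conservation law for each odd function $\Phi$ on the plane, namely $\curl[(\nabla\Phi)(y)]=0$ up to admissible errors. The div-curl lemma with $\Phi(y)=\sin(k\cdot y)$ then shows that $y$ converges in measure up to sign. This is Tartar's method \cite{Tartar}, used much as for the Aviles--Giga functional in \cite{ADM,DKMO} and, for line fields, in \cite{GMPS}.

Third, we locate the mass missed by this convergence. In a ball with few critical points, the connected components of a high superlevel set of $e$ are small, and a virial identity on each component bounds its mass.

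Finally, we use the conservation laws again to show that no geodesic in the support of the semiclassical measure can cross the limiting line field at a typical point.

\subsection{Statement of the main result in the local setting}\label{sec:statement}

In the next theorem $M$ has no boundary, but it need not be compact, complete, or orientable. Thus $M$ can be an open subset of a surface or the interior of a billiard table.

\begin{lettered}{A}[Semiclassical measures of solutions with $O(\lambda)$ critical points]\label{thm:A}
Let $u_j$ be real solutions of \eqref{eq:Helm} on a smooth Riemannian surface $M$, with $\lambda_j\to\infty$. Suppose that they are bounded in $L^2_{\rm loc}(M)$, have semiclassical measure $\mu$, and satisfy
\begin{equation}\label{eq:hyp}
\limsup_{j\to\infty}\lambda_j^{-1}N(u_j;E)<\infty\quad\text{for every compact }E\subset M.
\end{equation}
Then $\mu=\mu_\Gamma+\mreg$, where both measures are nonnegative and invariant under the geodesic flow, and the following hold.
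\begin{itemize}
\item[(i)] $\mu_\Gamma$ is carried by the unit tangent vectors of a family of geodesics whose union $\Gamma$ is closed and is locally a finite union of geodesic arcs. If $M$ is closed, then $\Gamma$ consists of finitely many closed geodesics, of total length at most $C_g\limsup_j\lambda_j^{-1}N(u_j;M)$.
\item[(ii)] $\pi_*\mreg=\rho\dA$ for some $\rho\in L^1_{\rm loc}(M)$.
\item[(iii)] For almost every $x$ with $\rho(x)>0$ there is $n_\infty(x)\in S_xM$ such that
\[
\supp\mu\cap S_xM\subset\{n_\infty(x),-n_\infty(x)\}.
\]
\end{itemize}
\end{lettered}

\begin{remark}[Both parts occur]
Consider the two examples from \cite[\S1.4]{XYZ}. The spherical harmonics $\operatorname{Re}(x_1+\mathrm ix_2)^j$ have $2j+2$ critical points and, after normalisation, $\mu=\mu_\Gamma$ with $\Gamma$ the equator. The functions $\cos(jx_1)\cos x_2$ on the square torus have $8j$ critical points, and $\mu=\mreg$ with $\rho=\frac12\cos^2x_2$ and $n_\infty=(1,0)$.
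\end{remark}

\subsection{Outline of the rest of the paper}

Section \ref{sec:recap} collects the standard results and identities that we use. Section \ref{sec:proofA} proves Theorem \ref{thm:A}, and Section \ref{sec:proofBC} deduces Theorems \ref{thm:B} and \ref{thm:C}.

\section{Recap of standard results and of the identities from \cite{GY,XYZ}}\label{sec:recap}

Throughout, $h=\lambda^{-1}$ and
\[
p=h\nabla u,\qquad H=h^2\nabla^2u,\qquad e=u^2+|p|^2,
\]
so that \eqref{eq:Helm} reads $\tr H=-u$. Tensors carry the Hilbert--Schmidt norm, and $K$ is the Gauss curvature.

\subsection{Semiclassical measures and compensated compactness}

The following facts are standard and local; see \cite[Chapter 5]{Zworski}. A sequence of solutions that is bounded in $L^2_{\rm loc}$, with $\lambda_j\to\infty$, has a subsequence with a semiclassical measure $\mu$. For every smooth vector field $v$,
\begin{equation}\label{eq:weak}
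\langle p_j,v\rangle^2\dA\rightharpoonup\pi_*\big(\langle\xi,v\rangle^2\mu\big)\qquad\text{and}\qquad e_j\dA\rightharpoonup m:=2\pi_*\mu
\end{equation}
as Radon measures, where $\xi$ is the fibre variable. Finally, $\mu$ is invariant under the geodesic flow: in each flow box it is the product of arclength along the orbits and a measure on a transversal.

\begin{theorem}[Murat--Tartar]\label{thm:divcurl}
Let $D\subset\R^2$ be a disc, and let $\alpha_j\to\alpha$ and $\alpha_j'\to\alpha'$ weak-$*$ in $L^\infty(D;\R^2)$. Suppose that each of $\curl\alpha_j$ and $\curl\alpha_j'$ has the form $\dv A_j+B_j$, with $A_j\to0$ in $L^2$ and $B_j$ bounded in $L^1$. Then $\det(\alpha_j,\alpha_j')\to\det(\alpha,\alpha')$ in distributions.
\end{theorem}

\begin{proof}[References for the proof]
The curls are also bounded in $W^{-1,\infty}$, so they are precompact in $H^{-1}_{\rm loc}$ by Murat's lemma. The div-curl lemma then applies. For both lemmas see \cite{Tartar} or \cite{Evans}.
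\end{proof}

\subsection{Pointwise identities}\label{sec:identities}

Fix a local orientation and let $J$ be rotation by $\pi/2$. Away from the critical points define
\[
n=\frac p{|p|},\qquad t=Jn,\qquad\omega(X)=\langle\nabla_Xn,t\rangle,\qquad q=\frac{|\nabla e|^2}{|p|^2},
\]
and
\[
S=p\otimes p-uH,\qquad Y=J\nabla e,\qquad\beta=\arcsin\big(u/\sqrt e\big).
\]
We write $\partial_te=\langle\nabla e,t\rangle$. Note that $\dv Y=0$, $Y(e)=0$, and $|Y|^2=|\nabla e|^2\leq eq$.

\begin{lemma}[Identities from {\cite[\S\S2--3]{GY}} and {\cite[\S4.1]{XYZ}}]\label{lem:id}
Away from the critical points,
\begin{gather}
|\omega|=\frac{|Ht|}{h|p|},\qquad q=\frac{4|Ht|^2}{h^2}=2|\omega||\nabla e|,\qquad\omega\wedge\rd e=\tfrac12q\dA,\label{eq:id1}\\
\tr S=e,\qquad\dv S=-hKup,\qquad|S-e\,n\otimes n|\leq h\sqrt{eq},\label{eq:id2}\\
\partial_te=-hY(\beta).\label{eq:id3}
\end{gather}
\end{lemma}

\begin{proof}
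Since $h\nabla p=H$, we have $\omega(X)=\langle Ht,X\rangle/(h|p|)$. Since $\tr H=-u$, we have $h\nabla e=2(H+u)p=2|p|JHt$. These two formulas give \eqref{eq:id1}.

The Ricci identity gives $h\dv H=(h^2K-1)p$, and the formula for $\dv S$ follows from the product rule. Next, $S-e\,n\otimes n=-u(H+u\,n\otimes n)$. The tensor in brackets is symmetric and trace free and maps $t$ to $Ht$, so its norm is $\sqrt2|Ht|$. This proves \eqref{eq:id2}.

Finally, $u=\sqrt e\sin\beta$ and $|p|=\sqrt e\cos\beta$. Therefore $|p|Y(\beta)=Y(u)=-h^{-1}|p|\partial_te$.
\end{proof}

\begin{lemma}[The modified stress tensor of {\cite[\S4.1]{XYZ}}]\label{lem:R}
Let $F\in C^\infty([0,\infty))$, with $F''$ compactly supported in $(0,\infty)$. With $F$ and its derivatives evaluated at $e$, put
\[
R_F=F'S+(F-eF')I-h\beta\,eF''\,t\otimes Y .
\]
Then, with the divergence taken in the last slot and in the sense of distributions near isolated critical points,
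\begin{align}
\big|R_F-F\,n\otimes n-(F-eF')\,t\otimes t\big|&\leq2h\big(|F'|+e|F''|\big)\sqrt{eq},\label{eq:R1}\\
|\dv R_F|&\leq2he|F''|q+h|K|\,|F'|e.\label{eq:R2}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{eq:R1} follows from \eqref{eq:id2}. The divergence of the first two terms of $R_F$ is
\[
F'\dv S+F''(S-e\,n\otimes n)\nabla e-eF''(\partial_te)t .
\]
By \eqref{eq:id3}, the divergence of the third term is $eF''(\partial_te)t-h\beta eF''\nabla_Yt$, and $|\nabla_Yt|\leq|\omega||Y|=q/2$. This proves \eqref{eq:R2} away from the critical points. For fixed $u$, both $R_F$ and $q$ are locally bounded, so isolated points do not contribute to the distributional divergence.
\end{proof}

\section{Proof of Theorem \ref{thm:A} (the main result in the local setting)}\label{sec:proofA}

We work in an isothermal chart $\Omega\subset\R^2=\C$ that is compactly contained in a larger one. Vectors and tensors are represented by their components in the orthonormal frame parallel to the axes. Balls $B_r=B_r(x)$ are Euclidean, have radius at most one, and have closure in $\Omega$. The notation $a\lesssim b$ means $a\leq Cb$, where $C$ depends only on the chart unless stated otherwise. The Euclidean divergence $\dv_0$ of a tensor $R$ satisfies
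\begin{equation}\label{eq:div0}
|\dv_0R|\lesssim|\dv R|+|R|.
\end{equation}
For $h\leq r$, interior elliptic estimates on balls of radius comparable to $h$ give
\begin{equation}\label{eq:ell}
\int_{B_{7r/4}}\big(|H|^2+|h\nabla H|^2\big)\dA\lesssim\int_{B_{2r}}e\dA .
\end{equation}

Passing to a subsequence does not change $\mu$. By \eqref{eq:hyp} we can therefore assume that
\[
h_j\sum_{x:\,\nabla u_j(x)=0}\delta_x\rightharpoonup\nu
\]
for a Radon measure $\nu$ on $M$. We often omit the index $j$.

\subsection{A local energy estimate}

\begin{lemma}[Local version of {\cite[Equation 2.8]{GY}}]\label{lem:energy}
If $h\leq r$, $c>0$, and $N(u;B_{2r})<\infty$, then
\begin{equation}\label{eq:energy}
h\int_{B_r\cap\{e\leq c\}}q\dA\lesssim c\,hN(u;B_{2r})+\frac1r\int_{B_{2r}}e\dA .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the index formula.}
Choose $\chi\in C_c^\infty(B_{3r/2};[0,1])$ equal to one on $B_r$, with $|\nabla\chi|\lesssim1/r$, and locally constant near every critical point. A radial function will do, since only finitely many radii have to be avoided. Let $O$ be the interval $(0,c)$ with the values of $e$ at the critical points in $B_{2r}$ removed. Let $f(0)=0$ and $f'\in C_c^\infty(O;[0,1])$. Then $0\leq f(s)\leq\min(s,c)$, and $\phi=\chi f(e)$ is locally constant near every critical point.

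The connection form $\omega$ satisfies $\rd\omega=-K\dA$, and its integral around a shrinking circle about a critical point $x$ tends to $2\pi\operatorname{ind}_x\nabla u$. By Stokes' theorem,
\[
\int\omega\wedge\rd\phi=2\pi\sum_x\phi(x)\operatorname{ind}_x\nabla u-\int K\phi\dA .
\]
An isolated zero of a gradient field on a surface has index at most one (see, e.g., \cite[\S2.1]{GY}). Hence, by \eqref{eq:id1},
\begin{equation}\label{eq:index}
\frac12\int\chi f'(e)q\dA\leq2\pi cN(u;B_{2r})+\int_{B_{2r}}|K|e\dA+\Big|\int f(e)\,\omega\wedge\rd\chi\Big| .
\end{equation}

\emph{Step 2: a consequence of Bochner's formula.}
Let $w=(|p|^2+\delta)^{1/2}$ with $\delta>0$. Then $h|\nabla w|\leq|H|$ and
\[
h^2\Delta w=\frac{|H|^2-w^{-2}|Hp|^2+(h^2K-1)|p|^2}w\geq\frac{|Ht|^2}w-C|p| .
\]
Multiply by $\widetilde\chi|u|$, where $\widetilde\chi\in C_c^\infty(B_{7r/4};[0,1])$ equals one on $B_{3r/2}$ and $|\nabla\widetilde\chi|\lesssim1/r$. Integrating by parts once, letting $\delta\to0$, and using \eqref{eq:ell}, we obtain
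\begin{equation}\label{eq:Kato}
\int_{B_{3r/2}}\frac{|u||Ht|^2}{|p|}\dA\lesssim\int_{B_{7r/4}}\big(\sqrt e\,|H|+e\big)\dA\lesssim\int_{B_{2r}}e\dA .
\end{equation}

\emph{Step 3: the last term in \eqref{eq:index}.}
Write $H_{nt}=\langle Hn,t\rangle$, and define $H_{nn}$ and $H_{tt}$ similarly. Then $\rd H_{nt}=(\nabla H)(n,t)+(H_{tt}-H_{nn})\omega$. Since $H_{nn}=-u-H_{tt}$, this reads
\[
u\,\omega=\rd H_{nt}-2H_{tt}\,\omega-(\nabla H)(n,t).
\]
Put $\psi(s)=f(s)/s$, so that $0\leq\psi\leq1$ and $|\psi'(s)|\leq1/s$. Then
\[
f(e)\,\omega=\psi(e)|p|^2\omega+\psi(e)u\big(\rd H_{nt}-2H_{tt}\,\omega-(\nabla H)(n,t)\big).
\]
The form $\rd\chi$ vanishes near the critical points, so
\[
\int\psi(e)u\,\rd H_{nt}\wedge\rd\chi=-\int H_{nt}\,\rd\big(\psi(e)u\big)\wedge\rd\chi ,
\]
and $h|\rd(\psi(e)u)|\leq|p|+2|H|$. Using \eqref{eq:id1} for the other terms, we find that
\[
\Big|\int f(e)\,\omega\wedge\rd\chi\Big|\lesssim\frac1{hr}\int_{B_{3r/2}}\Big(|p||H|+|H|^2+\frac{|u||Ht|^2}{|p|}+|u||h\nabla H|\Big)\dA\lesssim\frac1{hr}\int_{B_{2r}}e\dA ,
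\]
where the last step uses \eqref{eq:ell} and \eqref{eq:Kato}.

Insert this bound in \eqref{eq:index} and let $f'$ increase to $1_O$. Since $q=0$ almost everywhere on each level set of $e$, we obtain \eqref{eq:energy}.
\end{proof}

\subsection{Conservation laws and convergence in measure}

In this subsection, constants may also depend on the sequence, on the discs, and on fixed auxiliary functions, but not on $j$. By Lemma \ref{lem:energy} and \eqref{eq:hyp}, for every disc $D\Subset\Omega$ and every $c>0$,
\begin{equation}\label{eq:budget}
\int_{D\cap\{e\leq c\}}\big(q+|\nabla e|^2\big)\dA\lesssim h^{-1}.
\end{equation}
Following \cite[\S4]{XYZ}, we write $T\simeq T'$ on $D$ if
\[
T-T'=\dv_0A+B,\qquad\|A\|_{L^2(D)}\lesssim h^{1/2},\qquad\|B\|_{L^1(D)}\lesssim1 .
\]
We call a Lipschitz function $a$ a \emph{multiplier} if $\|a\|_{L^\infty}\lesssim1$ and $\|\nabla a\|_{L^2}\lesssim h^{-1/2}$. By the product rule, multiplication by a multiplier preserves $\simeq$. Smooth functions of multipliers are multipliers, and so are powers of the conformal factor. If $\chi\in C_c^\infty((0,\infty))$, then $\chi(e)$ is a multiplier by \eqref{eq:budget}.

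\begin{lemma}[One conservation law for each odd function]\label{lem:laws}
Let $\Phi\in C_c^\infty(\R^2\setminus\{0\})$ be real and odd, and let $y=n/e$. Then $\curl\big[(\nabla\Phi)(y)\big]\simeq0$ on every disc $D\Subset\Omega$.
\end{lemma}

\begin{proof}
Choose a compact interval $I\subset(0,\infty)$ such that $1/|\eta|\in I$ for all $\eta\in\supp\Phi$, and a compact interval $I'\subset(0,\infty)$ containing $I$ in its interior. Let $\chi$ be smooth, supported in the interior of $I'$, and equal to one near $I$. We regard plane vectors as complex numbers and write $\partial=\frac12(\partial_1-\mathrm i\partial_2)$. Steps 1 and 2 follow \cite[Lemmas 4.1 and 4.2]{XYZ}.

\emph{Step 1: two weak identities.}
Let $F\in C_c^\infty((0,\infty))$ equal $s^2$ on $I'$, and put
\[
G(s)=F(s)-\tfrac12sF'(s),\qquad W=\tfrac12eF'(e)n^2 .
\]
Then $W$ is bounded, $G=0$ on $I'$, and $W=e^2n^2$ wherever $e\in I'$. The tensor subtracted from $R_F$ in \eqref{eq:R1} is $G(e)I+\frac12eF'(e)(n\otimes n-t\otimes t)$, whose Euclidean divergence is $2\bar\partial[G(e)]+2\partial W$. Thus Lemma \ref{lem:R}, \eqref{eq:div0}, and \eqref{eq:budget} give, on every disc,
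\begin{equation}\label{eq:CR}
\partial W\simeq-\bar\partial[G(e)].
\end{equation}

Next, let $v$ be a vector field whose components are multipliers, and put $a=\chi(e)\,v\cdot t$. By \eqref{eq:id3},
\[
a\,\partial_te=-\dv(h\beta aY)+h\beta\,Y(a),\qquad|Y(a)|\lesssim|\chi(e)|\big(|\nabla v||\nabla e|+q\big).
\]
As in Lemma \ref{lem:R}, this holds in distributions. By \eqref{eq:budget},
\begin{equation}\label{eq:tang}
\chi(e)(v\cdot t)\,\partial_te\simeq0 .
\end{equation}

\emph{Step 2: smoothing $W$.}
Let $\zeta$ be a cutoff that equals one on $D$ and is supported in a slightly larger disc. By \eqref{eq:CR} and \eqref{eq:budget}, on $\R^2$,
\[
\partial(\zeta W)=\dv_0A+B+B',\qquad\|A\|_{L^2}+h\|B'\|_{L^2}\lesssim h^{1/2},\qquad\|B\|_{L^1}\lesssim1 .
\]
Put $Z=(1-h^2\Delta_0)^{-1}(\zeta W)\in C^1(\R^2)$, where $\Delta_0$ is the Euclidean Laplacian. Let $X$ be either $\zeta W-Z$ or $h\partial Z$. Then $X=h\mathcal K\partial(\zeta W)$, where $\mathcal K$ is $-4h\bar\partial(1-h^2\Delta_0)^{-1}$ or $(1-h^2\Delta_0)^{-1}$, respectively.

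The kernels of $(1-h^2\Delta_0)^{-1}$ and $h\nabla(1-h^2\Delta_0)^{-1}$ have finite $L^1$ norms that are independent of $h$, and $h\nabla\mathcal K$ is uniformly bounded on $L^2$. Therefore $\|X\|_{L^\infty}\lesssim1$, and $X$ is the sum of a term that is $O(h^{1/2})$ in $L^2$ and a term that is $O(h)$ in $L^1$. Pairing this sum with $X$ gives $\|X\|_{L^2}^2\lesssim h^{1/2}\|X\|_{L^2}+h$. Since $\|\nabla Z\|_{L^2}=2\|\partial Z\|_{L^2}$, we conclude that $Z$ is a multiplier and that
\begin{equation}\label{eq:ZW}
\|Z-W\|_{L^2(D)}\lesssim h^{1/2}.
\end{equation}
In particular $\partial Z\simeq\partial W$ on $D$. Since $\chi G'=0$, \eqref{eq:CR} gives
\begin{equation}\label{eq:CRZ}
\chi(e)\,\partial Z\simeq0 .
\end{equation}

\emph{Step 3: an algebraic identity.}
Since $\nabla\Phi$ is even, $\alpha(z)=(\nabla\Phi)(\bar z^{-1/2})$ is a well-defined smooth function, supported in $\{|z|^{1/2}\in I\}$. We claim that there are smooth functions $b$ and $V$, supported in the same set, such that the vector $V(z)$ is perpendicular to $\sqrt z$ and
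\begin{equation}\label{eq:algebra}
\curl[\alpha(Z)]=\operatorname{Re}\big(b(Z)\partial Z\big)+V(Z)\cdot\nabla|Z|^{1/2}.
\end{equation}
Indeed, where $Z\neq0$ choose a local branch $\eta=\bar Z^{-1/2}$, which is parallel to $\sqrt Z$, and put $\tau=J\eta/|\eta|$. The left-hand side of \eqref{eq:algebra} is a linear function of the matrix $D\eta$. It vanishes when $D\eta$ is a real multiple of the identity, because the Hessian of $\Phi$ is symmetric. These multiples are cut out by three independent real linear conditions, namely $\bar\partial\eta=0$ and $\tau\cdot\nabla|\eta|=0$. Equivalently, $\partial Z=0$ and $\tau\cdot\nabla|Z|^{1/2}=0$. The left-hand side is therefore a unique linear combination of these three real quantities, with smooth coefficients. By uniqueness, $b$ and $V$ do not depend on the branch. This proves the claim.

\emph{Step 4: conclusion.}
We have $(\nabla\Phi)(y)=\chi(e)\alpha(W)$. By \eqref{eq:ZW}, it suffices to show that $\curl[\chi(e)\alpha(Z)]\simeq0$. Let $\sigma\in C_c^\infty(\C)$ equal $|z|^{1/2}$ whenever $|z|^{1/2}\in I'$. By \eqref{eq:algebra},
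\[
\curl[\chi(e)\alpha(Z)]=\chi'(e)\det\big(\nabla e,\alpha(Z)\big)+\operatorname{Re}\big(b(Z)\chi(e)\partial Z\big)+\chi(e)V(Z)\cdot\nabla[\sigma(Z)].
\]
Where $\chi'(e)\neq0$ we have $\alpha(W)=0$. The first term is therefore $O(|\chi'(e)||\nabla e||Z-W|)$, which is bounded in $L^1$ by \eqref{eq:budget} and \eqref{eq:ZW}. The second term is $\simeq0$ by \eqref{eq:CRZ}.

For the third term, note that $\sigma(W)=e$ and $V(W)\cdot n=0$ wherever $e\in I'$. On that set, therefore,
\[
|\sigma(Z)-e|+|V(Z)\cdot n|\lesssim|Z-W|.
\]
Since $\chi(e)V(Z)$ is a multiplier, the product rule, \eqref{eq:budget}, and \eqref{eq:ZW} give
\[
\chi(e)V(Z)\cdot\nabla[\sigma(Z)]\simeq\chi(e)V(Z)\cdot\nabla e\simeq\chi(e)\big(V(Z)\cdot t\big)\,t\cdot\nabla e .
\]
The last expression is $\simeq0$ by \eqref{eq:tang}.
\end{proof}

\begin{proposition}[Convergence of the amplitude and the direction]\label{prop:compact}
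There are a Borel function $e_\infty\geq0$ in $L^1_{\rm loc}(\Omega)$ and a Borel unit vector field $n_\infty$ such that, along a subsequence,
\[
e_j\to e_\infty\quad\text{and}\quad e_j\,n_j\otimes n_j\to e_\infty\,n_\infty\otimes n_\infty\quad\text{almost everywhere in }\Omega.
\]
For $\Phi$ as in Lemma \ref{lem:laws}, let $\alpha_\Phi=(\nabla\Phi)(n_\infty/e_\infty)$, with $\alpha_\Phi=0$ where $e_\infty=0$. Then $\curl\alpha_\Phi$ is a locally finite signed measure.
\end{proposition}

\begin{proof}
Let $(\sigma_x)$ be the Young measure of a subsequence of $y_j=n_j/e_j$, viewed as maps into the Riemann sphere. Since $e_j$ is bounded in $L^1_{\rm loc}$, we have $\sigma_x(\{0\})=0$ for almost every $x$. Write $\langle\,\cdot\,\rangle$ for integration against $\sigma_x$ over $\C\setminus\{0\}$.

Apply Lemma \ref{lem:laws} and Theorem \ref{thm:divcurl} to a countable $C^1$-dense family of functions $\Phi$. For almost every $x$, we obtain
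\[
\big\langle\det(\nabla\Phi,\nabla\Phi')\big\rangle=\det\big(\langle\nabla\Phi\rangle,\langle\nabla\Phi'\rangle\big)\quad\text{for all odd }\Phi,\Phi'\in C_c^\infty(\R^2\setminus\{0\}).
\]
Take $\Phi(y)=\theta_\ell(|y|)\sin(k\cdot y)$, where $\theta_\ell\in C_c^\infty((0,\infty);[0,1])$ equals one on $[1/\ell,\ell]$ and satisfies $|\theta_\ell'(s)|\leq C/s$. Define $\Phi'$ in the same way with $k'$ in place of $k$. As $\ell\to\infty$, $\nabla\Phi$ converges boundedly to $k\cos(k\cdot y)$ on $\C\setminus\{0\}$. Hence
\[
\big\langle\cos(k\cdot y)\cos(k'\cdot y)\big\rangle=\big\langle\cos(k\cdot y)\big\rangle\big\langle\cos(k'\cdot y)\big\rangle
\]
whenever $\det(k,k')\neq0$, and so for all $k,k'$ by continuity.

The choice $k=k'=0$ shows that $\sigma_x(\C)\in\{0,1\}$. If $\sigma_x(\C)=1$, the choice $k=k'$ shows that every function $\cos(k\cdot y)$ is constant on $\supp\sigma_x$, so this support lies in a pair $\{\pm y_0\}$. In both cases the Young measure of $y_j^2$ is a point mass, and it is not located at $0$. Thus $y_j^2$ converges in measure, and almost everywhere along a subsequence. This gives the asserted limits, and $e_\infty\in L^1_{\rm loc}$ by Fatou's lemma. The last assertion follows by passing to the limit in Lemma \ref{lem:laws}.
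\end{proof}

\subsection{The concentrating part of the mass}

By \eqref{eq:weak} and Fatou's lemma, $\mc:=m-e_\infty\dA$ is a nonnegative measure. Constants again depend only on the chart, and $|E|$ denotes the area of $E$.

\begin{lemma}[Little mass concentrates in a ball with few critical points]\label{lem:conc}
There is $\Lambda_0$, depending only on the chart, with the following property. Suppose that $\Lambda\geq\Lambda_0$,
\[
\cM:=m(\overline{B_{10r}})>0,\qquad\text{and}\qquad\nu(\overline{B_{10r}})\leq r/\Lambda .
\]
Then, with $c=\Lambda\cM/r^2$,
\begin{equation}\label{eq:conc}
\mc(B_r)\lesssim\Lambda^{-1/2}\cM+c\,\big|\{e_\infty\geq c\}\cap B_{2r}\big| .
\end{equation}
\end{lemma}

\begin{proof}
Place the centre of the balls at the origin. Fix a smooth nondecreasing function $F_1$ with $F_1(s)=s$ on $[0,1]$ and $F_1=3/2$ on $[2,\infty)$, and put $F_a(s)=aF_1(s/a)$. Then
\[
R_{F_a}=S\ \text{ on }\{e\leq a\},\qquad R_{F_a}=\tfrac32aI\ \text{ on }\{e\geq2a\}.
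\]
By Lemma \ref{lem:energy}, $h\int_{B_{5r}\cap\{e\leq2c\}}q\dA\lesssim\cM/r$ for large $j$. In particular $h\sqrt{eq}\,1_{\{e\leq2c\}}\to0$ in $L^1(B_{5r})$. By Lemma \ref{lem:R} and \eqref{eq:div0}, for $a\in\{c/4,c\}$ and large $j$,
\begin{equation}\label{eq:Rint}
\int_{B_{5r}}|R_{F_a}|\lesssim\cM,\qquad\int_{B_{5r}}|\dv_0R_{F_a}|\lesssim\frac\cM r .
\end{equation}

\emph{Step 1: the components of $\{e>c/2\}$ are small.}
Let $R=R_{F_{c/4}}$, so that $R=\frac38cI$ on $\{e>c/2\}$. Suppose that a component of this open set meets $B_r$ and has diameter greater than $12d$, where $0<d\leq r/12$. It then contains a simple polygonal arc in $B_{2r}$ whose endpoints are at distance $6d$. After possibly exchanging the coordinates, the projection of this arc on the first axis contains an interval of length $3d$.

Let $Q=[-3r,3r]^2\subset B_{5r}$. By Fubini's theorem and \eqref{eq:Rint}, we can choose a vertical line over the first third of the interval, a vertical line over the last third, and a horizontal line at a height in $(-3r,-2r)$, such that the integral of $|R|$ along the part of each line in $Q$ is $\lesssim\cM/d$. We can also arrange that these parts avoid the critical points.

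Take a subarc $\gamma$ that joins the two vertical lines and otherwise lies strictly between them. Together with segments of the three lines, $\gamma$ bounds a polygonal Jordan domain in $Q$. Apply the divergence theorem on this domain to the second row of $R$. On $\gamma$ this row equals $(0,\frac38c)$, so its flux through $\gamma$ is at least $\frac38cd$. Therefore
\[
cd\lesssim\cM/d+\cM/r\lesssim\cM/d ,
\]
that is, $d\lesssim\Lambda^{-1/2}r$. If $\Lambda_0$ is large, it follows that every component $U$ of $\{e>c/2\}$ that meets $B_r$ satisfies
\begin{equation}\label{eq:diam}
\operatorname{diam}U\lesssim\Lambda^{-1/2}r\qquad\text{and}\qquad U\Subset B_{2r}.
\end{equation}

\emph{Step 2: a virial identity on each component.}
Let $T=S-R_{F_c}$. This tensor is supported in $\{e\geq c\}$, so its restriction to each $U$ in \eqref{eq:diam} has compact support in $U$. Choosing $x_U\in U$, we have
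\[
\int_U\tr T\,\rd x=-\int_U(x-x_U)\cdot\dv_0T\,\rd x .
\]
By \eqref{eq:id2}, \eqref{eq:div0}, \eqref{eq:ell}, and \eqref{eq:Rint}, $\int_{B_{2r}}|\dv_0T|\lesssim\cM/r$. Summing over the components and using \eqref{eq:diam}, we get
\[
\sum_U\int_U\tr T\,\rd x\lesssim\Lambda^{-1/2}\cM .
\]
On the other hand, $\tr S=e$ and $2F_c-eF_c'\leq3c$, so \eqref{eq:R1} gives
\[
\tr T\geq(e-3c)_+-2c\,1_{\{e\geq c\}}-Ch\sqrt{eq}\,1_{\{e\leq2c\}}.
\]
The components cover $B_r\cap\{e\geq c\}$, and thus
\[
\int_{B_r}(e_j-3c)_+\dA\lesssim\Lambda^{-1/2}\cM+c\,\big|\{e_j\geq c\}\cap B_{2r}\big|+o(1).
\]
By Proposition \ref{prop:compact}, $(e_j-3c)_+\dA\rightharpoonup m-\min(e_\infty,3c)\dA\geq\mc$, and
\[
\limsup_{j\to\infty}\big|\{e_j\geq c\}\cap B_{2r}\big|\leq\big|\{e_\infty\geq c\}\cap B_{2r}\big|.
\]
Letting $j\to\infty$ gives \eqref{eq:conc}.
\end{proof}

\begin{proposition}[Mass concentrates only on a set of finite length]\label{prop:length}
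The measure $\mc$ is carried by a Borel set $\Sigma\subset\Omega$ such that $\Haus(\Sigma\cap U)\lesssim\nu(U)$ for every open $U\subset\Omega$.
\end{proposition}

\begin{proof}
We use the differentiation theorems for Radon measures \cite[Chapter 2]{Mattila}.

We first show that $\mc$ is singular with respect to area. Almost every $x$ is a Lebesgue point of $e_\infty$ at which $\nu(B_r(x))=O(r^2)$ and $m$ has a finite density $\theta(x)\geq e_\infty(x)$. The density of $\mc$ at $x$ is $\theta(x)-e_\infty(x)$. Suppose that $\theta(x)>0$, and fix a large $\Lambda$. For small $r$, Lemma \ref{lem:conc} applies and $c\geq2\theta(x)$. Moreover $c$ stays bounded as $r\to0$, so the last term in \eqref{eq:conc} is $o(r^2)$. Hence $\theta(x)-e_\infty(x)\lesssim\Lambda^{-1/2}\theta(x)$. Letting $\Lambda\to\infty$, we see that $\mc$ has density zero almost everywhere.

Since $\mc$ is singular, at $\mc$-almost every $x$ we have
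\[
\int_{B_r}e_\infty\dA=o\big(m(B_r)\big)\qquad\text{and}\qquad r^{-2}m(B_r)\to\infty\qquad\text{as }r\to0.
\]
The second property gives radii $r_k\to0$ with $m(B_{20r_k})\leq400\,m(B_{r_k})$, since otherwise iteration would give $m(B_r)=O(r^2)$. If $\nu(\overline{B_{10r_k}})\leq r_k/\Lambda$ for infinitely many $k$, then for those $k$ the bound \eqref{eq:conc} and Chebyshev's inequality give
\[
(1-o(1))\,m(B_{r_k})\lesssim\big(\Lambda^{-1/2}+o(1)\big)\,m(B_{r_k}).
\]
This is false for some $\Lambda=\Lambda_1$ depending only on the chart. Therefore $\mc$ is carried by
\[
\Sigma=\Big\{x\in\Omega:\ \limsup_{r\to0}r^{-1}\nu\big(\overline{B_r(x)}\big)\geq(10\Lambda_1)^{-1}\Big\}.
\]
The bound on $\Haus(\Sigma\cap U)$ is the standard density estimate \cite[Theorem 6.9]{Mattila}.
\end{proof}

\subsection{Proof of Parts (i) and (ii) (the splitting of $\mu$)}

Call a maximal geodesic in $M$ a \emph{scar} if its unit tangent vectors have positive $\mu$-measure. There are at most countably many scars. Let $\Gamma$ be their union, let $\mu_\Gamma$ be the restriction of $\mu$ to their unit tangent vectors, and let $\mreg=\mu-\mu_\Gamma$. Both measures are invariant.

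By invariance, $m$ dominates a positive multiple of arclength on each compact arc of a scar. Arclength is singular with respect to area, so $\mc$ dominates the same multiple. Thus $\Haus$-almost every point of $\Gamma\cap\Omega$ lies in $\Sigma$, and
\begin{equation}\label{eq:length}
\Haus(\Gamma\cap U)\lesssim\nu(U)\quad\text{for every open }U\subset\Omega.
\end{equation}
In a small convex geodesic ball, two distinct chords meet in at most one point. A chord that meets the concentric ball of half the radius has length at least the radius. By \eqref{eq:length}, only finitely many such chords belong to scars. Hence $\Gamma$ is closed and is locally a finite union of geodesic arcs. If $M$ is closed, then finitely many arcs cover $\Gamma$, so there are finitely many scars and each is a closed geodesic. Summing \eqref{eq:length} over a finite atlas bounds their total length. This proves (i).

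Now write $\mu$ in a small flow box as the product of arclength and a transverse measure. The set $\Sigma$ has locally finite length, and distinct orbits in the box project to arcs that meet in at most one point. Hence only countably many of these orbits spend positive time over $\Sigma$. Only those that are atoms of the transverse measure contribute to $\mu(\pi^{-1}\Sigma)$, and they belong to scars. Therefore $\mreg(\pi^{-1}\Sigma)=0$. Since $m=e_\infty\dA$ off $\Sigma$ and $\Gamma$ has zero area,
\begin{equation}\label{eq:rho}
\pi_*\mreg=\tfrac12e_\infty\dA\quad\text{in }\Omega.
\end{equation}
This proves (ii), with $\rho=e_\infty/2$.

\subsection{Proof of Part (iii) (there is only one direction)}

\subsubsection*{Step 1: the directions that carry $\mreg$}

Let $v$ be a unit vector field with constant components. For every $c>0$,
\[
\langle p_j,v\rangle^2\leq\min(e_j,c)\langle n_j,v\rangle^2+(e_j-c)_+ .
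\]
Let $j\to\infty$ and then $c\to\infty$. By \eqref{eq:weak} and Proposition \ref{prop:compact},
\[
\pi_*\big(\langle\xi,v\rangle^2\mu\big)\leq e_\infty\langle n_\infty,v\rangle^2\dA+\mc .
\]
Disintegrate $\mreg$ over \eqref{eq:rho} into probability measures $\mu_x$ on $S_xM$, and compare absolutely continuous parts. For almost every $x$ with $e_\infty(x)>0$,
\[
\int\langle\xi,v\rangle^2\,\rd\mu_x(\xi)\leq2\langle n_\infty(x),v\rangle^2 ,
\]
first for a countable dense set of $v$ and then for all $v$. Taking $v=Jn_\infty(x)$ shows that $\mu_x$ is carried by $\{\pm n_\infty(x)\}$.

\subsubsection*{Step 2: no other direction is in the support}

Choose a countable family $\mathcal F$ of real odd functions $\Phi\in C_c^\infty(\R^2\setminus\{0\})$ with the following property. If $y\neq0$ and the unit vector $\xi$ is not parallel to $y$, then some $\Phi\in\mathcal F$ vanishes on a conic neighbourhood of $\pm\xi$ and satisfies $\nabla\Phi(y)\cdot\xi\neq0$. A countable family suffices because, for fixed $\Phi$, these conditions are open in $(y,\xi)$.

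By Proposition \ref{prop:compact}, almost every $x$ with $e_\infty(x)>0$ lies outside $\Gamma$ and satisfies, for every $\Phi\in\mathcal F$,
\begin{equation}\label{eq:goodx}
x\text{ is a Lebesgue point of }\alpha_\Phi\qquad\text{and}\qquad|\curl\alpha_\Phi|(B_r(x))=O(r^2).
\end{equation}
Fix such an $x$, and suppose that $(x,\xi)\in\supp\mu$ with $\xi\neq\pm n_\infty(x)$. Since $\Gamma$ is closed, $(x,\xi)\in\supp\mreg$. Choose $\Phi\in\mathcal F$ for the pair $(n_\infty(x)/e_\infty(x),\xi)$ and write $\alpha=\alpha_\Phi$. Then $\alpha(x)\cdot\xi\neq0$.

By Step 1, \eqref{eq:rho}, invariance, and Fubini's theorem, $\mreg$-almost every geodesic $\gamma$ has the following property. At almost every time $s$ at which it is in $\Omega$, the point $\gamma(s)$ is a Lebesgue point of $\alpha$ and $\gamma'(s)$ is parallel to $n_\infty(\gamma(s))$. For each small $r$, choose such a geodesic with initial data within $r^2$ of $(x,\xi)$, and parametrise it by Euclidean arclength $s\in[0,r]$. Its direction stays in the cone on which $\Phi$ vanishes, so $\alpha(\gamma(s))=0$ for almost every $s$. If $\alpha_\delta$ is a standard mollification of $\alpha$, then by dominated convergence
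\begin{equation}\label{eq:zero}
\int_\gamma\alpha_\delta\cdot\rd x\to0\quad\text{as }\delta\to0 .
\end{equation}

Fix $\varepsilon\in(0,1)$ and consider the translates $\gamma_a=\gamma+aJ\xi$ for $0\leq a\leq\varepsilon r$. For small $r$, the map $(s,a)\mapsto\gamma_a(s)$ is a diffeomorphism onto a subset of $B_{3r}(x)$, with Jacobian $1+O(r)$. For $\delta<r$, Stokes' theorem gives
\[
\Big|\int_{\gamma_a}\alpha_\delta\cdot\rd x-\int_\gamma\alpha_\delta\cdot\rd x\Big|\leq|\curl\alpha|(B_{4r}(x))+2\varepsilon r\|\alpha\|_{L^\infty}.
\]
Average over $a$, divide by $r$, and let $\delta\to0$. By \eqref{eq:goodx} and \eqref{eq:zero},
\[
\Big|\frac1{\varepsilon r^2}\int_0^{\varepsilon r}\!\!\int_0^r\alpha(\gamma_a(s))\cdot\gamma'(s)\,\rd s\,\rd a\Big|\leq O(r)+2\varepsilon\|\alpha\|_{L^\infty}.
\]
As $r\to0$, the left-hand side tends to $|\alpha(x)\cdot\xi|$, because $x$ is a Lebesgue point of $\alpha$. Since $\varepsilon$ is arbitrary, $\alpha(x)\cdot\xi=0$, which is a contradiction.

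This proves (iii) in $\Omega$. Countably many such charts cover $M$, and so Theorem \ref{thm:A} is proved.\qed

\section{Proofs of Theorems \ref{thm:B} and \ref{thm:C} (the application of Theorem \ref{thm:A} to Anosov and ergodic flows)}\label{sec:proofBC}

\begin{lemma}[Full support forces superlinear growth]\label{lem:full}
Let $u_j$ be real solutions of \eqref{eq:Helm} on a surface $M$, with $\lambda_j\to\infty$, bounded in $L^2_{\rm loc}$, and with semiclassical measure $\mu$. If $U\subset M$ is open and nonempty and $\pi^{-1}U\subset\supp\mu$, then $N(u_j;U)/\lambda_j\to\infty$.
\end{lemma}

\begin{proof}
Otherwise $N(u_j;U)/\lambda_j$ is bounded along a subsequence, and Theorem \ref{thm:A} applies on the surface $U$. By Part (i), $U\setminus\Gamma$ is open and nonempty, so it has positive $\pi_*\mu$-measure. By Part (ii), $\rho>0$ on a subset of $U$ of positive area. By Part (iii), some fibre $S_xM$ with $x\in U$ contains at most two points of $\supp\mu$. This contradicts the hypothesis.
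\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

If the theorem fails, there are $L>0$ and normalised real eigenfunctions $u_j$ with $\lambda_j\to\infty$ and $N(u_j;U)\leq L\lambda_j$. A subsequence has a semiclassical measure, and its support is $SM$ by Theorem \ref{thm:DJN}. This contradicts Lemma \ref{lem:full}.\qed

\subsection{Proof of Theorem \ref{thm:C}}

By the quantum ergodicity theorem, $(u_j)$ has a subsequence of density one whose semiclassical measure, over the interior of $M$, is the normalised Liouville measure. This is proved in \cite{Shnirelman,Zelditch,CdV} for closed surfaces and in \cite{GL,ZZ} for billiards. The Liouville measure has full support, so Lemma \ref{lem:full} applies to this subsequence for every nonempty open $U$.\qed

\end{document}
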